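# Sharp barriers for rank methods in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efremenko, Garg, Oliveira and Wigderson showed that rank methods cannot prove a lower bound above $2^d n^{\lfloor d/2\rfloor}$ for the rank of a tensor of order $d$ and side $n$. For $d\ge4$, later improvements still lose a factor exponential in $d$. We remove this loss. For even $d$, the best bound obtainable by a rank method is exactly $n^{d/2}$, so the ordinary flattening is optimal. For odd $d$ it is at most $\frac{2n}{n+1}n^{(d-1)/2}$, with equality for odd $n$ and $d\ge3$ in characteristic zero. For the Waring rank of forms of degree $2k$ in $n$ variables it is exactly $\binom{n+k-1}{k}$, so the catalecticant is optimal. We also obtain asymptotically exact barriers for forms of odd degree and for rectangular tensors of order three. The upper bounds hold over every infinite field. They follow from a bound on the number of sections of a semistable sheaf on a product of projective spaces.

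## 1. Introduction

### 1.1 Rank methods

Let $\mathbb F$ be an infinite field. Let $M(x_1,\dots,x_d)$ be a nonzero matrix, of any size, whose entries are polynomials over $\mathbb F$. Here $x_i$ is a block of $n_i\ge2$ variables, and every entry is homogeneous of degree $e_i$ in $x_i$. Put

$$
\rho(M)=\max_x\operatorname{rank}M(x),\qquad
\operatorname{Pot}(M)=\frac{\max\{\operatorname{rank}A: A\text{ is in the span of the values of }M\}}{\rho(M)} .
$$

Following [GMOW], we call $\operatorname{Pot}(M)$ the *potency* of $M$. We use the following notation.

- $\Pi(n_1,\dots,n_d)$ is the supremum of the potency over multilinear $M$, that is, with all $e_i=1$.
- $\Pi_d(n)=\Pi(n,\dots,n)$, with $d$ arguments.
- $W_d(n)$ is the supremum of the potency over matrices of forms of degree $d$ in one block of $n$ variables.

A rank method for tensors is a linear map $L$ from tensors to matrices. It is the same thing as the multilinear matrix $M=L(x_1\otimes\dots\otimes x_d)$. It proves that the rank and the border rank of a tensor $T$ are at least $\operatorname{rank}L(T)/\rho(M)$. Thus $\Pi_d(n)$ is the quantity $c(\Delta_0^T)$ of [EGOW]: the best bound, before rounding up, that any rank method gives for any tensor.

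For Waring rank one takes $M(x)=L(\ell_x^d)$, where $\ell_x$ is the linear form with coefficient vector $x$. The paper [EGOW] uses affine forms in $n$ variables, so its quantity $c(\Delta_0^W)$ is at most $W_d(n+1)$. The two are equal if the characteristic is zero or exceeds $d$.

### 1.2 Previous results

The main theorems of [EGOW] are

$$
\Pi_d(n)\le 2^dn^{\lfloor d/2\rfloor},\qquad W_d(n)\le(d+1)\binom{n-1+\lfloor d/2\rfloor}{n-1}.
$$

Garg, Makam, Oliveira and Wigderson [GMOW, §8] sharpened these to the *cactus barrier*. That barrier also arises from work of Bernardi–Ranestad [BR] and Gałązka [G1, G2], and Buczyński [B] proved it in full generality. It gives

$$
\Pi_d(n)\le\sum_{j\le d/2}\binom dj(n-1)^j+\sum_{j<d/2}\binom dj(n-1)^j,\qquad \Pi(a,b,c)\le2(a+b+c)-4,
$$

$$
W_{2k}(n)\le\binom{n+k-1}{k}+\binom{n+k-2}{k-1},\qquad W_{2k+1}(n)\le2\binom{n+k-1}{k}.
$$

The generic rank is trivially another upper bound, and it can be smaller when $n$ is small.

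Two further results concern order three.

- For $a\le b\le c$, Kothari, Moitra and Wein [KMW] proved the bound $b+c$ for matrices of the special shape $A(x_1)\otimes x_2x_3^{\mathsf T}$. They showed that Koszul flattenings approach this bound when $a\to\infty$ and $c/b$ is bounded.
- Lovitz [Lo, Theorem 1.2] recently proved over $\mathbb C$ that $\Pi_3(n)\le 2n^2/(n+1)$, with equality for odd $n$. His upper bound uses Kempf–Ness scaling and a fourth-moment inequality.

A barrier for order three does not give one for higher order by grouping factors, because grouping can increase $\rho$. To my knowledge, the cactus barrier is the best previous general bound for tensors of order at least four and for Waring rank.

### 1.3 New results

**Theorem 1 (tensors).** Let $\mathbb F$ be any infinite field and let $k\ge1$.

**(a)** For every format, $\Pi(n_1,\dots,n_d)\le\sqrt{n_1\cdots n_d}$. In particular,
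$$\Pi_{2k}(n)=n^k .$$

**(b)** We have
$$\Pi_{2k+1}(n)\le\frac{2n}{n+1}\,n^k .$$
Equality holds if $n$ is odd and $\operatorname{char}\mathbb F=0$. If $n$ is even, then $\Pi_{2k+1}(n)$ is at least $1-n^{-2}$ times this bound.

**(c)** If $a\le b\le c$, then $\Pi(a,b,c)<b+c$. If $m=\lceil (b+c)/a\rceil$ is at most $b$, then also $\Pi(a,b,c)>b+c-3m$.

**Theorem 2 (forms).** Let $\mathbb F$ be any infinite field, let $k\ge1$, and put $N=\binom{n+k-1}{k}$. Then

$$
W_{2k}(n)=N,\qquad N\le W_{2k+1}(n)\le\frac{2(n+k)}{n+2k+1}\,N .
$$

The ratio of $W_{2k+1}(n)$ to its upper bound tends to $1$ when either of $n,k$ is fixed and the other tends to infinity.

| Quantity | Previous barrier | This paper |
|---|---|---|
| $\Pi_4(n)$ | $6n^2-4n$ | exactly $n^2$ |
| $\Pi_5(n)$ | $20n^2-30n+12$ | at most $2n^3/(n+1)$ |
| $\Pi_{2k}(n)$, $n\to\infty$ | $\sim\binom{2k}{k}n^k$ | exactly $n^k$ |
| $\Pi_{2k+1}(n)$, $k\ge2$, $n\to\infty$ | $\sim2\binom{2k+1}{k}n^k$ | $\sim2n^k$ |
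| $W_{2k}(n)$ | $N+\binom{n+k-2}{k-1}$ | exactly $N$ |

The case $k=1$, $\mathbb F=\mathbb C$ of Theorem 1(b) is Lovitz's theorem. The new content is the upper bounds for all higher orders, for rectangular formats, for forms, and in positive characteristic. The matching lower bounds are known constructions or simple variants of them.

Cactus varieties do not explain these barriers. For ternary forms, cactus varieties equal secant varieties, because finite subschemes of the plane are smoothable. The generic border rank in degree $d$ is about $d^2/6$, yet by Theorem 2 rank methods stop at $(1+o(1))d^2/8$.

### 1.4 The general statement

For $n\ge2$, define a continuous increasing function on $[0,\infty)$ by

$$
\varphi_n(k+\theta)=\frac{\binom{n+k-1}{k}}{1-\theta\,\frac{n-1}{n+k}}\qquad(k\in\mathbb Z_{\ge0},\ 0\le\theta\le1).
\tag{1}
$$

Its reciprocal $w_n=1/\varphi_n$ linearly interpolates the values $1/\binom{n+k-1}{k}$ at the integers. The differences
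$$w_n(k)-w_n(k+1)=w_n(k)\,\frac{n-1}{n+k}$$
are positive and decrease with $k$. Hence **$w_n$ is positive, decreasing and convex**.

Given weights $\lambda_1,\dots,\lambda_d>0$, define for $\mu\ge0$

$$
\Phi(\mu)=\max\Big\{\prod_{i=1}^d\varphi_{n_i}(\alpha_i):\ \alpha_i\ge0,\ \sum_i\lambda_i\alpha_i=\mu\Big\}.
$$

This is an increasing function of $\mu$. All our upper bounds are cases of the following theorem.

**Theorem 3.** For every $M$ as in §1.1 and all positive weights,
$$\operatorname{Pot}(M)\le\Phi\Big(\tfrac12\sum_i\lambda_ie_i\Big).$$

The main ingredient is a statement about sheaves. The terminology is recalled in §2.

**Theorem 4.** Let $X=\prod_i\mathbb P^{n_i-1}$ over an algebraically closed field, and give $\mathcal O(a_1,\dots,a_d)$ the degree $\sum_i\lambda_ia_i$. Every semistable sheaf $E$ on $X$ of slope $\mu\ge0$ satisfies
$$h^0(E)\le\Phi(\mu)\operatorname{rk}E .$$

As in [EGOW], we bound the potency by finding a large block of zeros in $M$. That paper finds the block by a Taylor expansion at one point. We find it by cutting the Harder–Narasimhan filtration of the image sheaf of $M$ at the middle slope.

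The use of sheaves to study spaces of matrices goes back to Eisenbud–Harris [EH]. Landsberg–Ottaviani [LO1] used vector bundles to construct flattenings. Theorem 4 is an estimate of Le Potier–Simpson type [HL, §3.3] in which the bound on $h^0(E)/\operatorname{rk}E$ does not depend on the rank. For related bounds on $\mathbb P^2$, see [CHR].

## 2. Slopes and filtrations

All sheaves are coherent. Let $X$ be a product of projective spaces over a field. In this section the weights $\lambda_i\ge0$ are allowed to vanish.

If $\det E=\mathcal O(a_1,\dots,a_d)$, put $\deg E=\sum\lambda_ia_i$. If $E$ has positive rank, its *slope* is $\mu(E)=\deg E/\operatorname{rk}E$. A nonzero torsion-free sheaf $E$ is *semistable* if $\deg F\le\mu(E)\operatorname{rk}F$ for all $F\subseteq E$. A subsheaf $F\subseteq E$ is *saturated* if $E/F$ is torsion-free.

We use the following standard facts [HL, Chapter 1].

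- Rank and degree are additive in exact sequences. They can be computed on any open set whose complement has codimension at least two.
- Torsion sheaves have nonnegative degree, so saturating a subsheaf does not lower its degree.
- If $E$ is semistable, every quotient $Q$ of $E$ has $\deg Q\ge\mu(E)\operatorname{rk}Q$. If also $\mu(E)<0$, then $H^0(E)=0$.
- If $E$ is semistable, so are $E^{\oplus m}$ and $E^\vee\otimes\mathcal L$ for a line bundle $\mathcal L$. The latter has slope $\deg\mathcal L-\mu(E)$.

**Lemma 5.** Let $E\ne0$ be torsion-free. Let $\delta$ be a real function on its saturated subsheaves that takes only finitely many values above any given bound. Then there are saturated subsheaves $0=E_0\subsetneq\dots\subsetneq E_q=E$ and numbers $\beta_1\ge\dots\ge\beta_q$ such that

$$
\delta(F)-\delta(E_{j-1})\le\beta_j\operatorname{rk}(F/E_{j-1})
\tag{2}
$$

for every saturated $F\supseteq E_{j-1}$, with equality for $F=E_j$.

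*Proof.* A strict inclusion of saturated subsheaves increases the rank. Given $E_{j-1}\ne E$, choose a saturated $E_j\supsetneq E_{j-1}$ that maximizes
$$\beta_j=\frac{\delta(E_j)-\delta(E_{j-1})}{\operatorname{rk}(E_j/E_{j-1})}.$$
The maximum exists by the hypothesis on $\delta$. This gives (2). Taking $F=E_{j+1}$ in (2) gives $\beta_{j+1}\le\beta_j$. ∎

The lemma applies to $\delta=\deg$. Indeed, $E$ embeds in a sum of line bundles, so each integer $a_i$ in the determinant of a subsheaf is bounded above. The factors $E_j/E_{j-1}$ are then semistable, with nonincreasing slopes $\beta_j$. We call such a chain a *slope filtration*. The Harder–Narasimhan filtration is one example, but we do not need uniqueness.

**Lemma 6 (Abel summation).** Let $x_1\ge\dots\ge x_m$. Suppose that all partial sums $Z_i=z_1+\dots+z_i$ are at most $0$. If $Z_m=0$ or $x_m\ge0$, then $\sum x_iz_i\le0$.

*Proof.* We have $\sum x_iz_i=\sum_{i<m}(x_i-x_{i+1})Z_i+x_mZ_m$. ∎

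We need one deeper known result.

**Tensor product theorem.** On $\mathbb P^{n-1}$ over an algebraically closed field, with $\deg\mathcal O(1)=1$, the tensor product of a semistable vector bundle and a semistable sheaf is semistable.

In characteristic zero this is [HL, Theorem 3.1.4]. In every characteristic, the cotangent bundle $\Omega$ is stable of slope $-n/(n-1)$ [HL, §1.4]. In positive characteristic, the negativity of this slope implies that semistable sheaves remain semistable under all Frobenius pullbacks [MR, Theorem 2.1]. Tensor products of such strongly semistable sheaves are semistable modulo torsion, by [RR, Theorem 3.23]; see also [La, §6].

It follows that if $E$ is semistable of slope $\mu$ on $\mathbb P^{n-1}$, then

$$
\operatorname{Sym}^j\Omega\otimes E\ \text{ is semistable of slope }\ \mu-\frac{jn}{n-1},
\tag{3}
$$

because it is a torsion-free quotient of $\Omega^{\otimes j}\otimes E$ with the same slope.

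## 3. One projective space

The next proof is a higher-rank version of the classical Plücker count of vanishing orders.

**Proposition 7.** Let $\mathbb K$ be any field. Let $E$ be semistable of slope $\mu\ge0$ on $\mathbb P^{n-1}_{\mathbb K}$, with $\deg\mathcal O(1)=1$. Then $h^0(E)\le\varphi_n(\mu)\operatorname{rk}E$.

*Proof.* We first reduce to an algebraically closed field. A destabilizing subsheaf of $E_{\overline{\mathbb K}}$ would be defined over a finite extension $\mathbb K'$. Pushing it forward to $\mathbb P^{n-1}_{\mathbb K}$ multiplies its Hilbert polynomial by $[\mathbb K':\mathbb K]$, and so preserves its slope. The pushforward would destabilize $E^{\oplus[\mathbb K':\mathbb K]}$, which is impossible. Since $h^0$ is unchanged by field extension, we may assume $\mathbb K=\overline{\mathbb K}$.

Put $U=H^0(E)$, $h=\dim U$ and $r=\operatorname{rk}E$. We work on the open set where $E$ is locally free. Its complement has codimension at least two.

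Let $\mathcal P^j(E)$ be the bundle of principal parts of order $j$, with $\mathcal P^{-1}(E)=0$. Its fibre at a closed point $x$ is $E_x/\mathfrak m_x^{j+1}E_x$. In every characteristic there are exact sequences

$$
0\to\operatorname{Sym}^j\Omega\otimes E\to\mathcal P^j(E)\to\mathcal P^{j-1}(E)\to0 .
$$

Let $\mathcal N_j$ be the kernel of the Taylor expansion map $U\otimes\mathcal O\to\mathcal P^{j-1}(E)$. Then $\mathcal N_0=U\otimes\mathcal O$, and

$$
\mathcal N_j/\mathcal N_{j+1}\hookrightarrow\operatorname{Sym}^j\Omega\otimes E .
\tag{4}
$$

For large $j$, the Taylor map is injective on the fibre at a fixed point, by Krull's intersection theorem. It is then generically injective, so $\mathcal N_j=0$.

Let $u_j=\operatorname{rk}(\mathcal N_j/\mathcal N_{j+1})$. Then $\sum u_j=h$, and (4) gives $u_j\le r\binom{n-2+j}{j}$. By (3) and (4),

$$
0=\deg(U\otimes\mathcal O)=\sum_j\deg(\mathcal N_j/\mathcal N_{j+1})\le\sum_ju_j\Big(\mu-\frac{jn}{n-1}\Big).
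$$

Hence $\sum_j ju_j\le\frac{n-1}{n}\mu h$. Write $\mu=k+\theta$ with $k=\lfloor\mu\rfloor$. Then

$$
\Big(k+1-\frac{n-1}{n}\mu\Big)h\le\sum_j(k+1-j)u_j\le r\sum_{j=0}^k(k+1-j)\binom{n-2+j}{j}=r\binom{n+k}{k}.
$$

The last equality compares coefficients of $z^k$ in $(1-z)^{-2}(1-z)^{-(n-1)}=(1-z)^{-(n+1)}$. Finally,

$$
k+1-\frac{n-1}{n}\mu=\frac{n+k}{n}\Big(1-\theta\frac{n-1}{n+k}\Big),\qquad
\binom{n+k}{k}=\frac{n+k}{n}\binom{n+k-1}{k}.
$$

Comparing with (1) gives $h\le\varphi_n(\mu)r$. ∎

## 4. Products: proof of Theorem 4

In this section the ground field is algebraically closed. Write $X=P\times Y$, where $P=\mathbb P^{n-1}$ is the first factor and $Y$ is the product of the others. Let $\pi:X\to Y$ be the projection.

If $\det F=\mathcal O(a_1,\dots,a_d)$, put $\deg_PF=a_1$ and $\deg_YF=\sum_{i\ge2}\lambda_ia_i$. With $\lambda=\lambda_1$ we have

$$
\deg=\lambda\deg_P+\deg_Y .
$$

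Section 2 applies to each of these three degree functions. Sheaves on $Y$ carry the weights $\lambda_2,\dots,\lambda_d$. The pushforward under $\pi$ of a torsion-free sheaf is torsion-free.

**Lemma 8.** Let $R$ be torsion-free on $X$, with $\pi_*R\ne0$.

**(a)** If $R$ is $\deg_P$-semistable of slope $\alpha$, then $\alpha\ge0$ and $w_n(\alpha)\operatorname{rk}\pi_*R\le\operatorname{rk}R$.

**(b)** For every nonzero $H\subseteq\pi_*R$ there is a nonzero $I\subseteq R$ with $\deg_PI\ge0$ and $\deg_YI\ge\mu(H)\operatorname{rk}I$.

*Proof.* (a) Let $\mathbb K$ be the function field of $Y$, and let $R_{\mathbb K}$ be the restriction of $R$ to the generic fibre $\mathbb P^{n-1}_{\mathbb K}$. This restriction preserves rank and $\deg_P$, and every subsheaf of $R_{\mathbb K}$ comes from a subsheaf of $R$. So $R_{\mathbb K}$ is semistable of slope $\alpha$. Also $h^0(R_{\mathbb K})=\operatorname{rk}\pi_*R>0$. Hence $\alpha\ge0$, and Proposition 7 applies.

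(b) Replace $H$ by the first step of a slope filtration. This makes $H$ semistable and does not lower its slope. Let $I$ be the image of $\pi^*H\to R$, which is nonzero by adjunction.

By generic flatness, a finite locally free resolution of $I$ stays exact on $\{x\}\times Y$ for general $x\in P$. So $I|_{\{x\}\times Y}$ has rank $\operatorname{rk}I$ and degree $\deg_YI$. It is a quotient of $H$, whence $\deg_YI\ge\mu(H)\operatorname{rk}I$.

Likewise, for general $y\in Y$, the sheaf $I|_{P\times\{y\}}$ has degree $\deg_PI$. It is a quotient of a trivial bundle, whence $\deg_PI\ge0$. ∎

The pushforward of a semistable sheaf need not be semistable. The next proposition shows that it can have large rank only if its slopes are correspondingly small.

**Proposition 9.** Let $E$ be semistable of slope $\mu$ on $X$, with $\pi_*E\neq0$. Let $0=G_0\subset\dots\subset G_s=\pi_*E$ be a slope filtration, whose factors have ranks $g_t$ and slopes $\mu_t$. Put $\nu_t=(\mu-\mu_t)/\lambda$. Then all $\nu_t\ge0$, and

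$$
\sum_{t=1}^sg_t\,w_n(\nu_t)\le\operatorname{rk}E .
$$

*Proof.* Lemma 8(b), applied to $G_1$, gives a subsheaf of $E$ of slope at least $\mu_1$. So $\mu\ge\mu_1$, and $0\le\nu_1\le\dots\le\nu_s$.

**Step 1: three additive quantities.** Let $-c_t$ be the right derivative of $w_n$ at $\nu_t$, and put $b_t=w_n(\nu_t)+c_t\nu_t$. Since $w_n$ is convex and strictly decreasing, we have $c_1\ge\dots\ge c_s>0$ and

$$
b_t-c_t\alpha\le w_n(\alpha)\qquad\text{for all }\alpha\ge0 .
\tag{5}
$$

Put $c_{s+1}=0$ and $\gamma_t=c_t-c_{t+1}\ge0$.

By a *subquotient* $R=F/F'$ we mean a pair $F'\subseteq F$ of saturated subsheaves of $E$. Let $G_t(R)$ be the image of $G_t\cap\pi_*F$ in $\pi_*R$. These sheaves increase with $t$. By left exactness of $\pi_*$,

$$
G_t(R)\cong(G_t\cap\pi_*F)/(G_t\cap\pi_*F').
\tag{6}
$$

Put $g_t(R)=\operatorname{rk}G_t(R)-\operatorname{rk}G_{t-1}(R)\ge0$, and define

$$
\begin{aligned}
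B(R)&=\sum_tb_t\,g_t(R),\\
C(R)&=\sum_tc_t\,g_t(R)=\sum_t\gamma_t\operatorname{rk}G_t(R),\\
D(R)&=\sum_t\gamma_t\deg G_t(R).
\end{aligned}
$$

By (6), each of $B,C,D$ is additive along chains of saturated subsheaves. For $E$ itself,

$$
B(E)=\sum b_tg_t,\qquad C(E)=\sum c_tg_t,\qquad D(E)=\sum c_tg_t\mu_t .
\tag{7}
$$

**Step 2: subquotients that are semistable in one direction.** If $R$ is $\deg_P$-semistable of slope $\alpha$, then

$$
B(R)\le\operatorname{rk}R+\alpha\,C(R).
\tag{8}
$$

This is trivial if $\pi_*R=0$. Otherwise, (5) and Lemma 8(a) give
$$B(R)-\alpha C(R)=\sum_t(b_t-c_t\alpha)g_t(R)\le w_n(\alpha)\operatorname{rk}\pi_*R\le\operatorname{rk}R .$$

If $R$ is $\deg_Y$-semistable of slope $y$, then

$$
D(R)\le y\,C(R).
\tag{9}
$$

Indeed, Lemma 8(b) gives $\deg G_t(R)\le y\operatorname{rk}G_t(R)$ for every $t$, and $\gamma_t\ge0$.

**Step 3: a filtration on which both estimates can be used.** The function $F\mapsto C(F/0)$ takes finitely many values. Apply Lemma 5 to it. We get a chain $0=E_0\subset\dots\subset E_q=E$ and numbers $\beta_1\ge\dots\ge\beta_q$. Since $C\ge0$ on subquotients, $\beta_q\ge0$.

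Put $Q_j=E_j/E_{j-1}$. By (2) and additivity,

$$
C(F)\le\beta_j\operatorname{rk}F\ \text{ for all saturated }F\subseteq Q_j,\qquad C(Q_j)=\beta_j\operatorname{rk}Q_j .
\tag{10}
$$

Let $\delta$ be either $\deg_P$ or $\deg_Y$. Take a $\delta$-slope filtration of $Q_j$, with factors $R_i$ of $\delta$-slopes $x_1\ge x_2\ge\cdots$. By (10), the numbers $z_i=C(R_i)-\beta_j\operatorname{rk}R_i$ have nonpositive partial sums and total zero. Lemma 6 gives

$$
\sum_ix_i\,C(R_i)\le\beta_j\sum_ix_i\operatorname{rk}R_i=\beta_j\,\delta(Q_j).
$$

For $\delta=\deg_P$, sum (8) over the factors $R_i$. For $\delta=\deg_Y$, sum (9) over the factors $R_i$. We obtain

$$
B(Q_j)\le\operatorname{rk}Q_j+\beta_j\deg_PQ_j,\qquad D(Q_j)\le\beta_j\deg_YQ_j .
$$

The same coefficient $\beta_j$ occurs in both inequalities. Therefore

$$
\lambda B(Q_j)+D(Q_j)\le\lambda\operatorname{rk}Q_j+\beta_j\deg Q_j .
\tag{11}
$$

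**Step 4: semistability of $E$.** The numbers $\deg Q_j-\mu\operatorname{rk}Q_j$ have partial sums $\deg E_j-\mu\operatorname{rk}E_j\le0$. By Lemma 6 and (10),

$$
\sum_j\beta_j\deg Q_j\le\mu\sum_j\beta_j\operatorname{rk}Q_j=\mu\,C(E).
$$

Summing (11) over $j$ now gives $\lambda B(E)+D(E)-\mu C(E)\le\lambda\operatorname{rk}E$. By (7), the left side equals

$$
\lambda\sum_tg_t(b_t-c_t\nu_t)=\lambda\sum_tg_t\,w_n(\nu_t).
$$

Dividing by $\lambda$ finishes the proof. ∎

**Proof of Theorem 4.** We use induction on $d$. The case $d=1$ is Proposition 7, with the degree rescaled by $\lambda_1$.

For $d>1$ we may assume $\pi_*E\ne0$. Use the notation of Proposition 9, and let $\Phi_Y$ be the function $\Phi$ for $Y$.

If $\mu_t<0$, then $G_t/G_{t-1}$ has no sections. If $\mu_t\ge0$, then $\lambda\nu_t+\mu_t=\mu$ and $\nu_t\ge0$. So the definition of $\Phi$ gives $\varphi_n(\nu_t)\Phi_Y(\mu_t)\le\Phi(\mu)$. By induction and Proposition 9,

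$$
h^0(E)=h^0(\pi_*E)\le\sum_{t:\,\mu_t\ge0}g_t\,\Phi_Y(\mu_t)\le\Phi(\mu)\sum_tg_t\,w_n(\nu_t)\le\Phi(\mu)\operatorname{rk}E .\qquad∎
$$

## 5. From sheaves to rank methods: proof of Theorem 3

Put $\rho=\rho(M)$. Since $\mathbb F$ is infinite, $\rho$ is the largest size of a minor of $M$ that is nonzero as a polynomial. Passing to $\overline{\mathbb F}$ therefore preserves $\rho$ and does not lower the potency. So assume that $\mathbb F$ is algebraically closed.

Let $X=\prod\mathbb P^{n_i-1}$, let $\mathcal L=\mathcal O(e_1,\dots,e_d)$, and put $\sigma=\frac12\deg\mathcal L$. If the values of $M$ are linear maps $U\to V$, then $M$ is a map of sheaves

$$
U\otimes\mathcal O_X\longrightarrow V\otimes\mathcal L .
$$

Its image $E$ is torsion-free of rank $\rho$.

Take a slope filtration of $E$. Let $F$ be the step for which the factors of $F$ have slope greater than $\sigma$ and the factors of $E/F$ have slope at most $\sigma$. We allow $F=0$ and $F=E$. Applying Theorem 4 to the factors of $E/F$ gives

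$$
h^0(E/F)\le\Phi(\sigma)\operatorname{rk}(E/F).
$$

If $Q$ is a factor of $F$, then $Q^\vee\otimes\mathcal L$ is semistable of slope $2\sigma-\mu(Q)<\sigma$. Since $\operatorname{Hom}(Q,\mathcal L)=H^0(Q^\vee\otimes\mathcal L)$, Theorem 4 also gives

$$
\dim\operatorname{Hom}(F,\mathcal L)\le\Phi(\sigma)\operatorname{rk}F .
$$

In both estimates, sheaves of negative slope contribute nothing.

Now define the subspaces

$$
U_0=\ker\big(U\to H^0(E/F)\big),\qquad V_0=\ker\big(V^*\to\operatorname{Hom}(F,\mathcal L)\big).
$$

The second map uses the inclusion $F\subseteq V\otimes\mathcal L$. By the two estimates,

$$
\operatorname{codim}U_0+\operatorname{codim}V_0\le\Phi(\sigma)\rho .
$$

For $u\in U_0$, the section $Mu$ lies in $F$. Every $v\in V_0$ annihilates $F$. Hence $v(M(x)u)=0$ identically in $x$.

By linearity, $v(Au)=0$ for every $A$ in the span of the values of $M$. So $A$ maps $U_0$ into the annihilator of $V_0$, and

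$$
\operatorname{rank}A\le\operatorname{codim}U_0+\operatorname{codim}V_0\le\Phi(\sigma)\rho .\qquad∎
$$

## 6. The upper bounds in Theorems 1 and 2

**Theorem 2.** With one block of variables, Theorem 3 gives $W_d(n)\le\varphi_n(d/2)$. By (1),

$$
\varphi_n(k)=N,\qquad\varphi_n\big(k+\tfrac12\big)=\frac{2(n+k)}{n+2k+1}\,N .
$$

For tensors we use the simpler function

$$
f_n(k+\theta)=\frac{n^k}{1-\theta\frac{n-1}{n}}\qquad(k\in\mathbb Z_{\ge0},\ 0\le\theta\le1).
$$

It is continuous, is nondecreasing in $n$, and satisfies $f_n(\alpha+1)=nf_n(\alpha)$. Its logarithm is convex on each interval $[k,k+1]$ and equals $k\log n$ at each integer $k$. Since $\binom{n+k-1}{k}\le n^k$, it follows that

$$
\varphi_n(\alpha)\le f_n(\alpha)\le n^\alpha .
\tag{12}
$$

We also have

$$
f_n(\alpha)f_n(\alpha')\le f_n(\alpha+\alpha').
\tag{13}
$$

To see this, fix $\alpha+\alpha'$. The logarithm of the left side is convex between consecutive points at which $\alpha$ or $\alpha'$ is an integer. So its maximum is attained at such a point, and there (13) is an equality.

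**Theorem 1(a).** Take $\lambda_i=\log n_i$. By (12), $\Phi(\mu)\le \exp(\mu)$. Theorem 3 bounds the potency by $\exp(\frac12\sum\log n_i)=\sqrt{n_1\cdots n_d}$.

**Theorem 1(b).** Take all $\lambda_i=1$. By (12) and (13), $\Phi\le f_n$. Theorem 3 bounds the potency by $f_n(k+\frac12)=\frac{2n}{n+1}n^k$.

**Theorem 1(c).** Put $t=b/(b+c)\in(0,\frac12]$ and take the weights $(1,1,2-2t)$. Half their sum is $2-t$. By Theorem 3, (12), (13) and $f_a\le f_b$,

$$
\Pi(a,b,c)\le\max\{f_b(x)f_c(y):x,y\ge0,\ x+(2-2t)y=2-t\}.
$$

By piecewise convexity again, the maximum is attained where $x$ or $y$ is an integer. There are four such points. We bound the value at each, using $f_n(k+\theta)<n^k/(1-\theta)$ for $0<\theta<1$, and $\frac{t}{2-2t}\le t$.

| $(x,y)$ | strict upper bound on $f_b(x)f_c(y)$ |
|---|---|
| $(2-t,\ 0)$ | $b/t=b+c$ |
| $(1,\ \frac12)$ | $2b\le b+c$ |
| $(t,\ 1)$ | $c/(1-t)=b+c$ |
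| $(0,\ 1+\frac t{2-2t})$ | $c/(1-t)=b+c$ |

Hence $\Pi(a,b,c)<b+c$. ∎

## 7. Sharpness

### Even order and even degree

The ordinary flattening $(x_1\otimes\dots\otimes x_k)(x_{k+1}\otimes\dots\otimes x_{2k})^{\mathsf T}$ has $\rho=1$, and its values span all $n^k\times n^k$ matrices. So $\Pi_{2k}(n)\ge n^k$.

Let $u(x)\in\mathbb F^N$ be the vector of monomials of degree $k$, and fix a nonzero linear form $\ell$. Since $\mathbb F$ is infinite, we can choose $N$ points with $\ell\ne0$ whose vectors $u(x)$ form a basis. The sum of the values of $uu^{\mathsf T}$ at these points is invertible, and so is the sum of the values of $\ell\,uu^{\mathsf T}$. Both polynomial matrices have $\rho=1$. Hence $W_{2k}(n)\ge N$ and $W_{2k+1}(n)\ge N$.

The second inequality shows that the odd-degree bound is asymptotically exact for fixed $n$ and $k\to\infty$.

### Koszul flattenings

These are due to Landsberg and Ottaviani [LO1, LO2]. The short argument below follows [Lo, Lemma 3.1].

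Let $p,q\ge0$ and $s=p+q+1$. For $z\in\mathbb F^s$, let $K(z):\Lambda^p\mathbb F^s\to\Lambda^{p+1}\mathbb F^s$ be exterior multiplication by $z$. It has rank $\binom{s-1}{p}$ for $z\neq0$. Let $\epsilon_1,\dots,\epsilon_s$ be the standard basis of $\mathbb F^s$. Choose distinct $t_1,\dots,t_s\in\mathbb F$, and put $u_j=(1,t_j,\dots,t_j^p)^{\mathsf T}$ and $v_j=(1,t_j,\dots,t_j^q)^{\mathsf T}$.

**Lemma 10.** The matrix $A=\sum_jK(\epsilon_j)\otimes u_jv_j^{\mathsf T}$ is injective. Its rank is therefore $\binom sp(q+1)=s\binom{s-1}{p}$.

*Proof.* Suppose $A$ kills $\sum_{|I|=p}\epsilon_I\otimes\xi_I$. For every $(p+1)$-subset $J$ we get
$$\sum_{j\in J}\pm(v_j^{\mathsf T}\xi_{J\setminus j})\,u_j=0 .$$
The vectors $u_j$ with $j\in J$ are independent. So $v_j^{\mathsf T}\xi_I=0$ whenever $j\notin I$. For each $I$, these $q+1$ vectors $v_j$ form a basis, so $\xi_I=0$. ∎

The span of the values of $K(x_1)\otimes x_2x_3^{\mathsf T}$, in the format below, contains a direct sum of $m$ copies of $A$. Thus

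$$
\Pi\big(p+q+1,\ m(p+1),\ m(q+1)\big)\ge m(p+q+1).
\tag{14}
$$

The same bound holds in every larger format, since variables may be left unused.

**Rectangular tensors.** Take $m=\lceil(b+c)/a\rceil$, $p+1=\lfloor b/m\rfloor$ and $q+1=\lfloor c/m\rfloor$. Then $p+q+1\le a$ and $m(p+q+1)>b+c-3m$. This completes Theorem 1(c).

**Odd order.** Replacing $M$ by $M\otimes yz^{\mathsf T}$, with two new blocks $y,z$, shows that $\Pi_{d+2}(n)\ge n\,\Pi_d(n)$. Hence

$$
\Pi_{2k+1}(n)\ge n^{k-1}\Pi_3(n).
\tag{15}
$$

For even $n$, take $m=2$ and $p=q=n/2-1$ in (14). This gives Landsberg's bound $\Pi_3(n)\ge2n-2$ [L]. By (15),
$$\Pi_{2k+1}(n)\ge(2n-2)n^{k-1}=(1-n^{-2})\frac{2n}{n+1}n^k .$$

For odd $n$ we use Lovitz's result [Lo, Theorem 1.2]: over $\mathbb C$, the flattening $K(x_1)\otimes x_2x_3^{\mathsf T}$ of $n\times n\times n$ tensors with $p=q=(n-1)/2$ has potency $2n^2/(n+1)$. Both ranks in this potency are generic ranks of polynomial matrices with integer coefficients. The result therefore holds over every field of characteristic zero. With (15), this completes Theorem 1(b).

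**Odd degree, $k$ fixed and $n\to\infty$.** Take $p=q=\lfloor\sqrt n\rfloor$, and let $m$ be maximal with $2p+1+m(p+1)\le n$. Use one group $z$ of $2p+1$ variables, and $m$ groups $y_1,\dots,y_m$ of $p+1$ variables each.

Let $u(y)$ be the concatenation of the vectors $\bigotimes_{i\in S}y_i$ over all $k$-subsets $S\subseteq\{1,\dots,m\}$. The matrix

$$
M=K(z)\otimes u(y)u(y)^{\mathsf T}
$$

has entries of degree $2k+1$, and $\rho(M)=\binom{2p}{p}$.

Over an infinite field, the span of the values of $M$ is the span of its coefficient matrices. It therefore contains the values of each multihomogeneous component of $M$. The component of degree two in every $y_i$ with $i\in S$ is the single diagonal block

$$
K(z)\otimes\bigotimes_{i\in S}y_iy_i^{\mathsf T}.
$$

Since $p=q$, we have $u_j=v_j$ in Lemma 10. So the span of the values of this block contains the invertible matrix $A\otimes I\otimes\dots\otimes I$. Summing over $S$ gives

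$$
W_{2k+1}(n)\ge\frac{2p+1}{p+1}\binom mk(p+1)^k=(2-o(1))\frac{n^k}{k!}=(2-o(1))N .
$$

This completes the proof of Theorem 2. ∎

## 8. What remains open

We have determined the optimal potency exactly for every even order and every even degree. In characteristic zero we have also determined it for every odd order $d\ge3$ with odd $n$. For odd order and even $n$, a factor $1-n^{-2}$ separates the bounds. For forms of odd degree, the upper bound is shown to be sharp only asymptotically.

Like the theorems of [EGOW], these results concern linear maps from tensors or forms to matrices. They do not restrict nonlinear flattenings such as those of Doležálek and Michałek [DM].
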